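# Near-Optimal Update Time for Dynamic Suffix Arrays

Claude

*Autonomous unpublished manuscript*

**Abstract.** The suffix array $SA$ of a text lists its suffixes in lexicographic order, and the inverse suffix array $iSA$ gives the rank of each suffix. We maintain both for a text of length at most $n$ under substitutions, insertions, deletions and cut-paste operations. An update takes $\log n\,(\log\log n)^{O(1)}$ expected amortized time, and a lookup takes polylogarithmic time. The fastest previous update with polylogarithmic lookups took $O(\log^{3+o(1)}n)$ time. We also show that polylogarithmic lookups force $\Omega(\log n/\log\log n)$ update time, so our bound is optimal up to powers of $\log\log n$.

## 1 Introduction

The suffix array [16] underlies text indexing, the Burrows-Wheeler transform and many other string algorithms. It is hard to maintain under edits, since one substitution can reorder a linear number of suffixes. A dynamic suffix array is therefore a data structure that answers lookups without storing the array.

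The early solution of Salson et al. [21] needs linear time per update in the worst case. Amir and Boneh [3] obtained the first sublinear bounds, with $\tilde O(n^{\varepsilon})$ time per lookup and $\tilde O(n^{1-\varepsilon})$ time per substitution. They later achieved polylogarithmic lookups with $\tilde O(n^{2/3})$ update time [4]. Kempa and Kociumaka [13] made all operations polylogarithmic. Their structure answers $SA$ lookups in $O(\log^4 n)$ time and $iSA$ lookups in $O(\log^5 n)$ time, and performs updates in $O(\log^{3+o(1)}n)$ time. Nishimoto and Tabei [19] obtained compressed space with $O(\log^8 n)$ update time.

The cubic bound has a natural explanation. An edit changes contexts at each of $\log n$ length scales, and each changed context is a point in a planar range counting structure. Even logarithmic planar updates would leave a cost of $\log^2 n$. We show that all the scales together can be handled for about the price of one.

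**Theorem 1.** *A text of length at most $n$ can be maintained under substitutions, insertions, deletions and cut-paste operations in $\log n\,(\log\log n)^{O(1)}$ expected amortized time per update. It supports $iSA$ lookups in $O(\log^8 n)$ and $SA$ lookups in $O(\log^{10}n)$ expected time. Answers are always correct. The expected space and preprocessing time are $n\log n\,(\log\log n)^{O(1)}$.*

**Theorem 2.** *In the cell-probe model with $\Theta(\log n)$-bit cells, any Las Vegas structure that answers $SA$ lookups, or $iSA$ lookups, in time $t_q$ has amortized update time $\Omega(\log n/\log(t_q\log n))$. This holds even for substitutions over four letters.*

The contributions of this paper are:

1. We determine the update time of dynamic suffix arrays with polylogarithmic lookups, up to powers of $\log\log n$.
2. We introduce the *stabbing tree*, a rectangle counting structure whose insertion cost depends on the diversity of the coordinates along a line.
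3. We obtain the same update time for the Burrows-Wheeler transform, the LCP array and suffix tree navigation.

Our lookups are slower than those of [13], and their bounds are deterministic and worst-case. From [13] we take the use of locally consistent anchors and planar counting at every scale. Section 3 builds on the logarithmic method [7], packed counting and wavelet structures [6, 8, 9], recursive grids [2] and exponential search trees [5]. Section 4.5 adapts heavy paths [22].

Section 2 collects the string tools and Section 3 presents the stabbing tree. Sections 4 and 5 prove Theorem 1, and Section 6 proves Theorem 2. Applications and open problems follow.

## 2 Preliminaries

Strings and ranks are indexed from 0. We write $S[i..j)$ for a factor and $\overline S$ for the reverse of $S$. Letters are $O(\log n)$-bit integers, and the text ends with a unique smallest letter $\$$ that updates do not touch. We use a word RAM with $\Theta(\log n)$-bit words.

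The notation $\hat O$ hides powers of $\log\log n$, and $\gamma=\lceil\sqrt{\log n}\rceil$. Randomness is used only for hashing, and we omit the words "expected" and "amortized". We start afresh after every $n$ updates, building the text by concatenating its letters. All structures therefore have polynomial size.

**Fact 1.** *Each of the following takes $\hat O(1)$ time.*

- *In a growing ordered list: inserting next to a given element, comparing two elements, adding an element to a subset, and finding the predecessor of an element in a subset [11, 14].*
- *In a compacted trie that grows by adding leaves and subdividing edges: finding the longest common prefix of two nodes [10], and locating a prefix of a node's string [15].*

Overlapping subsets are handled by inserting copies of elements. Each list also has a balanced tree for binary search. We keep the Euler tour of each trie as a list, in which a string $V$ has two marks $V^-<V^+$ enclosing the marks of its extensions. This order on marks extends to all strings.

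**Fact 2** (signature encoding [1, 17]; see also [18]). *For some $\rho=O(\log^* n)$, a collection of strings can be maintained under non-destructive splits and concatenations, in $\hat O(\log n)$ time each, together with parses of levels $0,\dots,h=O(\log n)$ as follows.*

*The level-0 phrases are the letters. To form level $k+1$, equal adjacent level-$k$ phrases are grouped into maximal* runs, *and the runs are cut into phrases of two to four runs. A lone run forms one phrase. Whether a cut is made depends only on the $\rho$ runs on each side. Each phrase has a symbol identifying its sequence of runs, and phrases are equal when their symbols are. Level $h$ has one phrase.*

Equal strings have equal top symbols, so binary search gives the longest common prefix of two factors in $\hat O(\log^2 n)$ time. Put $r=2\rho+2$.

**Lemma 1.** *Consider two occurrences of a string. A level-$k$ phrase that has at least $r$ level-$k$ phrases on each side within one occurrence also appears at the corresponding place in the other. No margin is needed on a side where both occurrences reach the ends of their strings. In particular, the numbers of whole level-$k$ phrases in the two occurrences differ by at most $2r$.*

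**Proof:** Use induction on $k$. A level-$(k+1)$ phrase with this margin has at least $2r$ runs on each side. All but the outermost $r$ level-$k$ phrases on each side are shared. Hence so are the phrase's own runs and the nearest $r-1\ge\rho$ runs on each side, and these determine the cuts. □

### 2.1 Sorting Contexts

Append to every string an unparsed end marker $\#$, smaller than all letters. Let $p$ be a level-$k$ boundary of a string $S$. Its *tag* consists of the $r$ preceding symbols. Its *context* consists of the $r$ symbols on each side. Both may be shorter near the ends.

The *word* of $p$ is the factor $[p,e_k(p))$, where $e_k(|S|)=|S|+1$ and otherwise
$$e_0(p)=p+1,\qquad e_{k+1}(p)=e_k(p').$$
Here $p'$ lies $\rho$ level-$k$ runs after the level-$(k+1)$ phrase starting at $p$, or at $|S|$ if the string ends earlier. The *name* of $p$ is its tag together with its word.

**Lemma 2.** *The word of $p$ covers the phrase at $p$, ends within $r$ phrases, and is determined by the context. Suppose $q$ is a level-$k$ boundary with the same tag, possibly in another string, and the word of $p$ occurs at $q$. Then $q$ has the same word and starts the same phrase.*

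**Proof:** Use induction on $k$, noting that $e_k$ is monotone. A level-$(k+1)$ word ends within $\rho+r$ runs after its first phrase, and the next $r-1$ phrases contain that many runs. For the last claim, apply the induction hypothesis successively to the level-$k$ boundaries from $p$ to $p'$. The same runs then follow $q$. With the tag, they determine the cuts up to the end of the phrase. □

Thus a suffix can be read as a sequence of level-$k$ names. For two suffixes with the same tag, the first differing names have the same tag and mismatching words, which decide the comparison.

For every level and tag we keep a trie of words and a trie of selected suffixes. We keep the mirror-image tries for reversed strings. A split or concatenation involving $T=LR$ is called a *seam* at $z=|L|$.

**Lemma 3.** *In $\hat O(\log n)$ time per seam we can keep the words of all strings in the tries. Within this time we can also insert the suffix and reversed prefix of $T$ at any $\hat O(\log n)$ boundaries, provided that each level-$k$ boundary among them lies within $O(r)$ level-$(k+1)$ phrases of $z$.*

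**Proof:** We read the $O(r)$ phrases around the seam on every level top-down, in run-length form. Names are memoized by context. By Lemma 1, only $O(r)$ contexts per level are new. We process them bottom-up.

A level-$(k+1)$ word is a sequence of level-$k$ names spanning $O(r)$ runs. Call a name *repeating* if its tag is $A^r$ and its phrase is $A$. As in [12], we encode a maximal block $\nu^q$ of a repeating name, followed by $\nu'$, as $(\nu,0,q)$ if $\nu'<\nu$ and as $(\nu,1,-q)$ otherwise. Inside a run all but $O(r)$ names coincide. We thus get a prefix-free, order-preserving code with $O(r^2)$ entries.

Insert this code into a trie of codes, using Fact 1 or integer predecessor search at each node. The Euler tour of that trie gives the neighbors of the new word. Its common prefix with a neighbor is found by scanning the two codes and making one query in a level-$k$ trie. Fact 1 then locates the insertion point. The total time is $\hat O(1)$.

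For a suffix at a level-$k$ boundary $p$, skip $\rho+1$ runs, the first of which may be partial. Let $p^*$ be the $(r+1)$-th level-$(k+1)$ boundary from there on. The code consists of the names from $p$ through the boundary $\rho$ runs after $p^*$, followed by the level-$(k+1)$ suffix at $p^*$. If the string ends earlier, the names alone suffice.

The names determine $p^*$ and its tag, so the same insertion method applies once the suffix at $p^*$ is present. A distance of $D$ phrases from $z$ becomes at most $D/2+O(r)$ on the next level. The recursion therefore visits only $O(r)$ further boundaries per level. Reversed strings are symmetric. □

Any prefix of an inserted string can now be made a trie node in $\hat O(1)$ time.

## 3 The Stabbing Tree

A *box* is a product of two intervals whose endpoints are elements of ordered lists. It carries a sign $\pm1$. Query points lie between list elements, and a *stabbing query* returns the signed number of boxes containing the point. Replacing a box by four signed corners turns stabbing queries into dominance sums.

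**Definition 1.** *Nonnegative numbers $\alpha_i,\beta_i$ are* budgets *for a family of boxes if the following holds for every horizontal line and every $t$. Among the boxes crossed by the line, those with $\alpha_i\le t$ have $O(2^t)$ distinct $x$-coordinates, and those with $\beta_i\le t$ have $O(2^t)$ distinct $y$-coordinates.*

Budgets can always be capped at $O(\log n)$. They appear only in the analysis. Our goal is to insert box $i$ in time $\hat O(1+\alpha_i+\beta_i/\gamma)$.

**Lemma 4.** *Let $a,b=O(\log n)$. Points with an $a$-bit and a $b$-bit integer coordinate can be inserted in $\hat O(1+a+b/\gamma)$ time if their weight is $\pm1$, and in $O(\log^2 n)$ time otherwise. A dominance sum takes $O(\log^2 n)$ time.*

**Proof:** For arbitrary weights, store the total of every nonempty product of two dyadic intervals in a hash table.

For unit weights, treat the two signs separately, and suppose first that $a=b=\gamma$. Keep fewer than $\log n$ recent points in a list, and the others in groups of distinct sizes $2^i\lceil\log n\rceil$. A group of $m$ points stores its sorted $y$-coordinates, packed, and the wavelet matrix of its $x$-coordinates. This consists of $\gamma$ bit vectors. The $t$-th lists the $t$-th most significant bits, after the $y$-order has been stably partitioned by bits $1,\dots,t-1$ in turn. A dominance sum needs a binary search and $O(\gamma)$ rank queries.

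By table lookup, merging, interleaving or stably partitioning packed sequences of $M$ bits takes $O(1+M/\log n)$ time, as does building a rank directory. So a full list becomes a group in $\hat O(1)$ time per point.

To unite two groups, merge their $y$-coordinates and record each point's origin in a bit vector $\pi$. For each $t$, interleave the two $t$-th vectors according to $\pi$, and then stably partition $\pi$ by the result. This costs $O(m\gamma/\log n)$. A group exceeding $2^{3\gamma}$ points is replaced by $2^{2\gamma}$ weighted points. Each point thus takes part in $O(\gamma)$ unions, at total cost $O(\gamma^2/\log n)=O(1)$. A query takes $O(\log n)$ time.

In general, cut both coordinates into $\gamma$-bit digits. For each pair of digit positions and each pair of preceding prefixes, keep the structure above on the two digits. A point enters $\lceil a/\gamma\rceil\lceil b/\gamma\rceil=O(1+a+b/\gamma)$ structures. A query classifies points by the first differing digit in each coordinate, and visits $O(\log n)$ structures. □

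**Lemma 5.** *Up to $m$ signed points with list coordinates can be inserted in $\hat O(\log m)$ time each, with dominance sums in $\hat O(\log^3 n)$ time.*

**Proof:** Let $\theta$ be a sufficiently large power of $\log n$. For $m\le\theta^4$, use the logarithmic method on static range trees.

Otherwise, partition the points into vertical slabs and into horizontal slabs of at most $\theta\sqrt m$ points, breaking ties by arrival. A full slab is split at its median, so there are $g=O(\sqrt m/\theta)$ slabs. Give them monotone $O(\log m)$-bit labels, with $O(\log n)$ amortized label changes per new slab [11].

Insert each point, by its two labels, into Lemma 4, and keep the cell totals explicitly. A split or label change is repaired by $O(g)$ weighted insertions. These cost $g^2\log^{O(1)}n$ in total, which is $O(1)$ per point.

Each slab has a static range tree for the points present at its creation, and a recursive structure for later points. A query uses the grid and two slabs. The insertion time satisfies $t(m)\le2t(\theta\sqrt m)+\hat O(\log m)$. Each recursive step halves $\log m-2\log\theta$, so $t(m)=\hat O(\log m)$, and a query visits $O(\log m)$ structures. □

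**Lemma 6.** *Suppose the boxes use known sets of at most $u$ coordinates on each axis. They can be inserted in total time $O(u^4\log n)+\hat O(\sum_i(1+\alpha_i+\beta_i/\gamma))$, with stabbing queries in $O(\log^5 n)$ time.*

**Proof:** Build a balanced search tree on the gaps between consecutive $y$-coordinates. The *class* of a box is the highest gap that it spans. All boxes of a class are crossed by one line. A query needs only the $O(\log u)$ classes on its search path.

Within a class, a coordinate used $f$ times so far belongs to *tier* $\lfloor\log f\rfloor$. Label it by its rank in its tier, and keep one instance of Lemma 4 for each pair of tiers. Whenever a coordinate enters a tier, move the contents of all instances into one $u\times u$ table of prefix sums, and relabel. Explicit corner totals let us do this in $O(u^2)$ time, and it happens $O(u^2\log n)$ times.

Suppose a class uses $x$-coordinates $M$ times in all, and uses the coordinate $c$ exactly $f_c$ times. At its $f$-th use, the tier of $c$ has at most $2M/f$ members. The total label length is therefore
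$$O(M)+\sum_c f_c\log(M/f_c).$$
Let $t_c$ be the least $\lceil\alpha_i\rceil$ over boxes of the class that use $c$. Definition 1 gives $\sum_c4^{-t_c}=O(1)$. By Gibbs' inequality, the total label length is $O(M+\sum_c f_ct_c)=O(\sum_i(1+\alpha_i))$. The same argument applies to $y$-coordinates and $\beta_i$. Lemma 4 completes the proof. □

**Lemma 7** (stabbing tree). *Any boxes with budgets $\alpha_i,\beta_i$ can be inserted online in total time $\hat O(\sum_i(1+\alpha_i+\beta_i/\gamma))$, with stabbing queries in $\hat O(\log^5 n)$ time.*

**Proof:** *The tree.* Order the horizontal sides of the boxes by $y$-coordinate, breaking ties by arrival, and store them in the leaves of a multiway tree. A node owns the strip from its first side to the first side of the next node.

Let $\epsilon=1/50$, let $W_0$ be a sufficiently large power of $\log n$, and put $W_t=W_{t-1}^{1+\epsilon}$. A node of height $t$ with more than $W_t$ sides is split into nodes with $\Theta(W_t/\log^2 n)$ sides each. The height is $O(\log\log n)$. An internal node of capacity $W$, including the root, has at least $W^{1-\epsilon}$ sides and at most $W^{2\epsilon}$ children. Fact 1 locates the leaf of a new side.

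For each box with a side below an internal node $v$, we store at $v$ a *slice*: the part of the box covering the children of $v$ strictly between its two sides. Empty slices are dropped. A leaf stores the boxes with a side in it, using Lemma 5. A query sums the answers along its search path. Each box containing the point is counted once, at the lowest node of the path holding one of its sides.

When a node splits, the new nodes are built from scratch. Each box with a side in the old node also adds $O(1)$ slices to the parent. At a split, only an $O(1/\log^2 n)$ fraction of the sides have taken part in an earlier split at that height. So a box produces $O(1)$ slices per height, apart from an $O(1/\log^2 n)$ fraction of all slices, for which we can afford budget $O(\log n)$. A node of capacity $W$ receives $O(W)$ slices during its life.

*One node.* An $x$-coordinate becomes *popular* once $W^{0.9}$ slices of the node have used it. Slices with two popular $x$-coordinates go to Lemma 6, with $u=O(W^{0.1})$. We restart that structure, keeping its contents in the table, whenever a child splits or a coordinate becomes popular. The total overhead is $O(W^{0.5}\log n)$.

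Slices inherit the budgets of their boxes. This is clear for $\alpha_i$. Between restarts, a $y$-coordinate of a slice bounds the node, the child just split, or a child holding a side of its box. All sides with the same coordinate give at most three bounds of the last kind. So $\beta_i$ remains valid.

The other slices go to Lemma 5, at cost $\hat O(\log W)$ each. This is within budget when $\alpha_i>\epsilon\log W$. Slices with $\alpha_i\le\epsilon\log W$ use $O(W^{3\epsilon})$ distinct $x$-coordinates, since one line per child crosses them all. Thus only $O(W^{0.96})$ of them go to Lemma 5. Both overheads are paid for by the at least $W^{0.98}$ sides that the node holds at its creation. □

## 4 Dynamic Inverse Suffix Array

### 4.1 The Idea

Let $\mathrm{less}_P(S)$ be the number of suffixes of $S$ that mismatch $P$ and have the smaller letter at the first mismatch. For the text $S$ we have $iSA[i]=\mathrm{less}_{S[i..]}(S)$. We show how to compute $\mathrm{less}_P(S)$ for any parsed string $P$. Symbols created for a query are discarded afterwards.

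For a seam $T=LR$ at $z$, a *tile* is a product $[a,a')\times[b,b')$ of *starts* before $z$ and *ends* from $z$ on. A *hit* is a start $i$ such that $T[i..]$ first mismatches $P$ at one of the ends, with the smaller letter. Then
$$\mathrm{less}_P(T)-\mathrm{less}_P(L)-\mathrm{less}_P(R)$$
is the number of hits in $[0,z)\times[z,|T|)$.

An update consists of $O(1)$ seams and of creating or discarding single letters. So $\mathrm{less}_P(S)$ is a signed sum over all past seams and letters. We give concatenations sign $+1$ and splits sign $-1$.

We cut each seam's tile into $\hat O(\log n)$ smaller tiles and represent them by boxes. The budget $\alpha$ measures how much rarer the neighborhood of $z$ becomes on the next scale, so these budgets telescope. The budgets $\beta$ telescope over blocks of $\gamma$ scales, which Lemma 7 can afford. The exception is the tiles whose ends are very close to $z$. For those we store simplified boxes and correct the error at query time.

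### 4.2 Tiles and Boxes

Let $z_k^{-t}$ be the level-$k$ boundary $t$ phrases before the last boundary at or before $z$, clipped to 0. Define $z_k^{+t}$ symmetrically. Then $z_{k+1}^{-t}\le z_k^{-2t}$. Put
$$a_k=z_k^{-8r},\qquad b_k=z_k^{+8r},\qquad Z_k=T[a_k..b_k),$$
with $a_k=b_k=z$ for $k<0$. Group the levels into *blocks* $[g,G)$, where $g$ is a multiple of $\gamma$ and $G=g+\gamma$.

For $k\in[g,G)$, the interval $[a_{k+1},a_k)$ consists of $O(r)$ maximal stretches $I$ of equal level-$k$ phrases. We use the following tiles, ignoring empty ones.

| Kind | Tile | Level | Anchor $s$ |
|---|---|---|---|
| right | $[a_g,z)\times[b_g,b_G)$ | $g$ | $z_g^{+2r}$ |
| near | $I\times[z,b_g)$ | $k$ | $2r$ phrases after $I$ |
| far | $I\times[b_g,b_G)$ | $k$ | $2r$ phrases after $I$ |
| coarse | $[a_G,a_g)\times[z,b_g)$ | $g$ | $s_g=z_g^{-2r}$ |

The right, near and far tiles, together with $[a_0,z)\times[z,b_0)$, partition $[0,z)\times[z,|T|)$. A coarse tile is the union of the near tiles of its block, and is used only for corrections.

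There is one modification. Suppose the run containing $I$ ends at a position $m>b_k$. Its far tile then keeps only the ends $[b_g,b_k)$. The rest becomes a *periodic* tile $I\times[b_k,m)$ and a *tail* tile $I\times[m,b_G)$. The tail tile is anchored $8r$ phrases before $m$.

Let $Q_k$ be the number of phrases in the level-$k$ run containing $z$. These runs are nested, so $\prod_kQ_k\le n$.

Each start $i$ of $[a_0,z)\times[z,b_0)$ is a hit exactly when $P\#$ lies between $T[i..b_0)^+$ and $T[i..z)^+$. A single letter also contributes on an interval. We keep the signed endpoints of these intervals in one balanced tree. The strings have length $O(r)$, so this costs $\hat O(\log n)$ per seam.

In an anchored tile, the *offset* of a hit $i$ is $j=s-i$. At least $2r$ phrases separate the anchor from the starts, and likewise from the ends. By Lemma 1, $j$ is a boundary of $P$ with the same level and context as $s$. We therefore keep separate structures for each kind, level and context.

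The box of the tile $[a,a')\times[b,b')$ is
$$\Big(\overline{T[a..s)}^{\,+},\ \overline{T[a'..s)}^{\,+}\Big)\times\Big(T[s..b')^+,\ T[s..b)^+\Big).$$
Lemma 3 supplies its coordinates.

Let $X=P[0..j)$. The tile has a hit at offset $j$ exactly when two conditions hold: $P\#[j..]$ lies in the vertical interval, and $X$ is a suffix of $T[a..s)$ but not of $T[a'..s)$. The indicator of the second condition is the indicator of the horizontal interval just after $\overline X^{+}$, minus its indicator just before $\overline X^{-}$. So two stabbing queries count the hits at a given offset. The query points are located by binary search in $\hat O(\log^3 n)$ time.

Far, tail and coarse boxes go into stabbing trees. So do right boxes, with the axes exchanged. Near tiles are treated in Section 4.5.

### 4.3 Counting Hits in Periodic Regions

Fix a level $k$. The *lead run* of $P$ is the run containing its $(r+1)$-th phrase; let $A$ be its phrase. If there is no such run, this level has no hits. A boundary of $P$ is *deep* if it has at least $20r$ phrases of the lead run on each side. The other boundaries, up to $11r$ phrases after the lead run, are *shallow*. There are $O(r)$ shallow boundaries.

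**Lemma 8.** *Every hit of a right, near, far or tail tile has a shallow or deep offset. With $\hat O(\log n)$ time per seam, we can count the hits with deep offsets, and the hits of periodic tiles, in $\hat O(\log^2 n)$ time per level.*

**Proof:** Between a hit and its anchor, the phrases of $T$ form a stretch of equal phrases followed by at most $11r$ others. By Lemma 1, all but the first $r$ phrases of $P[0..j)$ are among these. This proves the first claim.

*Deep offsets.* If $j$ is deep, then the $19r$ phrases before $s$ and the phrase after $s$ equal $A$. So the starts and the anchor lie in one run of $A$. Call such a tile *repetitive*.

By construction, either $b'$ or the end of that run lies within $15r$ phrases after $s$. Hence $A^{20r}$ is not a prefix of $T[s..b')$. In the second case this follows by comparing with the lead run, since Lemma 1 would otherwise extend the run in $T$.

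Consequently, for deep $j$, the vertical condition depends only on the tile. It says that $T[s..]$ first departs from $A^\infty$ at one of the ends, with a smaller letter. Call the tile *active* if so. We test this at insertion by comparing the suffixes at $s$ and $s-|A|$, which have the same tag.

Write $s-a=Q|A|$ and $s-a'=Q'|A|$. An active tile has a hit at a deep offset $j$ exactly when $P[0..j)$ is a suffix of a power of $A$ and $Q'<\lceil j/|A|\rceil\le Q$. The first condition is the same for all deep $j$. The values $\lceil j/|A|\rceil$ form an interval $(d',d]$ of integers. With $t_+=\max(t,0)$,
$$|(Q',Q]\cap(d',d]|=(Q-d')_+-(Q-d)_+-(Q'-d')_++(Q'-d)_+.\tag{1}$$

It therefore suffices to keep, for each kind and each $A$, a *ramp table*: a multiset of signed integers $Q$ that returns $\sum\pm(Q-d)_+$ for a given $d$. Use one binary trie of counts and sums for each bit length. Insertion takes $O(\log(2+Q))$ time and a query takes $O(\log n)$ time.

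*Periodic tiles.* A hit forces $P$ to begin with a suffix of a power of the tile's phrase, containing at least $16r$ copies. By Lemma 1 that phrase is $A$, and its copies are aligned with the lead run.

So there are no hits unless $P$ follows this periodic string from its beginning and first departs from it with a larger letter. Suppose it departs $d$ copies after the copy in which it begins. The hits then correspond to the copies in $I$ that lie exactly $d$ copies before a copy in $[b_k,m)$. By (1), their number is a signed sum of four terms $(Q-d)_+$ with $Q\le Q_k$ independent of $P$. Another ramp table counts them.

*Update time.* Tail and periodic tiles store numbers at most $Q_k$, and $\sum_k\log Q_k\le\log n$.

For an active near or far tile, $T[a..z)$ has period $|A|$. If $Q\ge11r$, then $z-a_k<11r|A|$. Otherwise $A^{11r}$ would occur both with $11r$ phrases and with at most $8r$, contradicting Lemma 1. In either case $Q\le11r(z-a_{k+1})/(z-a_k)$, and the logarithms of these ratios telescope. □

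### 4.4 Bounding the Budgets

Let $F(V)$ be the number of occurrences of $V$ in the strings $T$ of all seams so far. It is polynomially bounded and does not increase when $V$ is extended.

**Lemma 9.** *Fix a string $Y$ and a number $t\ge0$. There are $O(2^t\log n)$ strings, each occurring in some seam string, with the following property. If $U$ is a prefix of $Y$ and $F(XU)\ge2^{-t}F(U)>0$, then $X$ is a suffix of one of them. Likewise, there are $O(2^t\log n)$ such strings of which one has prefix $UX$ whenever $F(UX)\ge2^{-t}F(U)>0$.*

**Proof:** For each integer $e$, let $U_e$ be the shortest prefix of $Y$ with $F(U_e)<2^{e+1}$. If $2^e\le F(U)<2^{e+1}$, then $F(XU_e)\ge2^{e-t}$. The maximal strings $X$ satisfying this inequality account for disjoint sets of occurrences of $U_e$, so there are at most $2^{t+1}$. For the second claim, take the maximal right extensions of $U_e$. □

For a seam, define
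$$\varphi_k=\log F(T[a_k..z)),\qquad \Delta_g=\log\frac{F(Z_{g-2})}{F(Z_{G+1})},\qquad \mu_g=\log\frac{z-a_G}{z-s_g}.$$

**Lemma 10.** *Consider tiles of one kind, level and context. Budgets below are given up to a constant factor and an additive $O(\log\log n)$.*

*(a) We may take $\alpha=\varphi_{k-2}-\varphi_{k+2}$ for near and far tiles, $\alpha=\varphi_{g-2}-\varphi_{G+1}$ for coarse tiles, and $\alpha=\log Q_k$ for tail tiles. Right tiles are mirror images of coarse tiles.*

*(b) Among the near or far boxes crossed by a horizontal line, those with $\mu_g\le t$ have $O(2^tr\log n)$ distinct values of $s_g-s$.*

*(c) We may take $\beta=\mu_g+\Delta_g$ for far and tail tiles.*

*We use the budget $O(\log n)$ instead when the outermost boundary involved, $a_{k+2}$, $a_{G+1}$ or $b_{G+1}$, is an end of $T$. For each seam this affects $O(1)$ levels or blocks.*

**Proof:** For the boxes crossed by one horizontal line, the strings $T[s..b)$ are prefixes of a single string $Y$.

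(a) For a near or far tile, put $U=T[s..z)$ and $X=T[a_{k+2}..s)$. Since $U$ contains $T[a_{k-2}..z)$, we have $F(XU)\ge2^{-\alpha}F(U)$. So if $\alpha\le t$, then $X$ is a suffix of one of the strings from Lemma 9. Fix an occurrence of each of these strings.

By Lemma 1, $a'$ corresponds to one of the last $O(r)$ level-$k$ boundaries of that occurrence. The position $a$ is the start of the run containing the phrase before $a'$. This leaves $O(2^tr\log n)$ possible $x$-coordinates.

For a coarse tile use $X=T[a_{G+1}..s)$. Then $a_g$ and $a_G$ are among the last $O(r)$ boundaries of their levels. For a tail tile, the context fixes $A$, and the $x$-coordinates are reversed powers of $A$ with exponent at most $Q_k$.

(b) Group the tiles by $e=\lceil\log(z-s)\rceil$. In each group, take the tile with the longest $T[s..z)$. By Lemma 1, every value $s_g-s$ in the group marks a level-$g$ boundary in this string.

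Each tile has $2r$ whole level-$g$ phrases in $T[s_g..z)$, and this factor has length at least $2^{e-1-t}$. By Lemma 1 again, an interval of that length contains only $O(r)$ of the values. All values lie in $[0,2^e]$, so the group has $O(2^tr)$ of them.

(c) For a far tile, first fix $s_g-s$ using (b). The string $U=T[s_g..b_g)$ is then a prefix of a fixed suffix of $Y$. It contains $Z_{g-2}$, and its extension $T[s_g..b_{G+1})$ lies in $Z_{G+1}$. If $\Delta_g\le t$, Lemma 9 leaves $O(2^t\log n)$ strings of which this extension is a prefix. In a fixed occurrence of each, $b_g$, $b_k$ and $b_G$ are among the first $O(r)$ boundaries of their levels, by Lemma 1. This bounds the number of $y$-coordinates.

For a tail tile, use $U=T[s..m)=A^{8r}$ and its extension $T[s..b_{G+1})$. Here $Z_{g-2}$ is a factor of $A^{4r+1}$, and hence of $U$. The boundaries $m$ and $b_G$ are again among the first $O(r)$ of their levels.

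Finally, a nonempty tile has $a_k>0$ or $b_g<|T|$ on the relevant side. The boundaries $a_k$ and $b_k$ are monotone in $k$, so only $O(1)$ levels or blocks are exceptional. □

### 4.5 Counting Hits in Near Tiles

The vertical interval of a near tile depends on the letters immediately around $z$, which may be very diverse. We cannot afford this diversity on every level. We replace most of these intervals by intervals that depend on far less information.

Fix a level $k\in[g,G)$ and a context. Read every suffix that starts at such a boundary as a sequence of level-$g$ names. The *stem* $u$ of a near tile is the part of $T\#[s..]$ ending with the name at $s_g$. By Lemma 2, it spells a prefix of $T[s..z)$.

A *branch* of $u$ is an extension by $11r$ further names, or by fewer if $\#$ is reached. We identify a branch with the string that it spells.

**Observation 1.** *If $v$ is a branch of a tile's stem, then $(v^-,v^+)$ lies inside the tile's vertical interval or is disjoint from it.*

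**Proof:** The tile's own branch has $T[s..b_g)$ as a prefix, so its interval is disjoint. Any other branch mismatches $T\#[s..]$, and that mismatch decides the comparison for all its extensions. □

Let $\theta$ be a sufficiently large power of $\log n$. Every $\theta$-th tile of a stem contributes its suffix as a *token*. Tokens are kept in a balanced tree with subtree sizes.

At its first token, a stem $u$ chooses a *reference*: the branch of the median token extending $u$. Whenever another branch holds more than two thirds of the tokens extending $u$, that branch becomes the reference.

The first $\theta$ tiles of a stem are stored as their own boxes. A later tile is stored as a *proxy*, which is its box with the vertical interval shrunk to $(v^-,v^+)$ for the reference $v$. If these two intervals are disjoint, nothing is stored. When the reference changes, we cancel the old proxies by inserting them with opposite signs, and insert new ones.

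All these boxes go into the stabbing tree for the level and context, and also into a private stabbing tree for the stem. Ramp table entries of near tiles are likewise stored a second time under their stem.

A stem is *off* for a suffix $Y$ if it has a reference, and $Y$ extends the stem but not the reference. By Observation 1, the stored boxes of any other stem give exact answers at $Y$.

**Lemma 11.** *A set of $O(r\log n)$ stems containing all stems that are off for $Y$ can be found in $\hat O(\log^5 n)$ time. A near tile costs $\hat O(1+\alpha+\mu_g/\gamma)$ amortized time, with $\alpha$ as in Lemma 10.*

**Proof:** *Finding the stems.* Let $w(\ell)$ count the tokens with prefix $Y[0..\ell)$. For each $i\ge0$, use binary search to find the largest $\ell$ with $w(\ell)\ge(3/2)^i$.

If $u$ is off, then the branch of $Y$ holds at most two thirds of the tokens extending $u$. So one of these values $\ell$ falls between the end of $u$ and the end of that branch. By Lemma 2, the last name of $u$ starts at one of the last $O(r)$ level-$g$ boundaries before $\ell$. We list all such stems.

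A new token can change the reference only at stems that were off for it before its insertion. Detecting reference changes thus takes polylogarithmic time per token, independently of $\theta$. This is $O(1)$ per tile.

*Budgets.* A proxy lies inside its original box, so $\alpha$ and Lemma 10(b) still apply. Along a horizontal line, $s_g-s$ determines the stem. The line meets the interval of at most one branch of that stem. So each stem contributes at most $2\theta+2$ distinct $y$-coordinates, and $\beta=\mu_g+O(\log\log n)$ is a budget.

*Replacing proxies.* Between consecutive reference changes at $u$, the number of tokens extending $u$ at least doubles. Thus there are $O(\log n)$ changes.

Let $\lambda(u)$ be the final number of tokens extending $u$ outside its largest branch. Suppose the proxy of its $f$-th tile is replaced $q\ge2$ times. The last two references are distinct, and each holds $\Omega(2^qf/\theta)$ tokens. Hence $\lambda(u)=\Omega(2^qf/\theta)$.

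A token contributes to $\lambda(u)$ only if its branch holds at most half of the tokens extending $u$. Along any one token, this happens for $O(r\log n)$ stems. With $M$ tiles in all,
$$\sum_u\lambda(u)=O(Mr\log n/\theta).$$
So all but $O(Mr/\log^3 n)$ tiles have their proxies replaced only $O(\log\log n)$ times. Each remaining tile costs $\hat O(\log^2 n)$ in total, which is $O(M)$ overall. Lemma 7 gives the claimed time. □

**Counting the hits of a block.** The *base offset* of a hit $i$ of a near tile is $p=s_g-i$. It is a level-$g$ boundary of $P$. Given the level and the offset $j$, the base offset and the stem determine each other through the names of $P$.

Apply Lemma 11 to $P\#[j..]$ for every level of the block and every shallow $j$. Let $\mathcal S$ be the set of base offsets of the listed stems. It has size $\hat O(\gamma\log n)$. We then proceed as follows.

1. Sum the answers for near tiles over all levels of the block, using the stabbing trees at shallow offsets and the ramp tables at deep offsets. Terms whose base offset is outside $\mathcal S$ are exact.
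2. For each $p\in\mathcal S$, subtract all terms with base offset $p$, using the private structures of the stems.
3. For each $p\in\mathcal S$, add the number of hits of coarse tiles at offset $p$. This is exactly the number of hits of near tiles with base offset $p$.

Step 2 considers $O(r)$ offsets $j$ for each level and each $p$. This is clear for shallow offsets. For deep offsets, an active tile has $p-j\le z-s<20r|A|$, by the proof of Lemma 8. The ramp table of the stem gives its hits at each such $j$.

### 4.6 Total Time

Fix a seam. The sequences $\varphi_k$ and $\log F(Z_k)$ are monotone and take values in $[0,O(\log n)]$. Also, $z-s_g\ge\max(1,z-a_{g-2})$ whenever the block has near or far tiles. Each of
$$\sum_k(\varphi_{k-2}-\varphi_{k+2}),\qquad\sum_g(\varphi_{g-2}-\varphi_{G+1}),\qquad\sum_g\Delta_g,\qquad\sum_g\mu_g$$
therefore telescopes to $O(\log n)$.

A block has $O(r\gamma)$ near, far and tail tiles. Their terms $\beta/\gamma$ add up to $\hat O(1+\mu_g+\Delta_g)$. There are only $O(\gamma)$ coarse and right tiles in all, and for these we take $\beta=O(\log n)$. The exceptional budgets of Lemma 10 add $\hat O(\log n)$. By Lemmas 3, 7, 8 and 11, a seam costs $\hat O(\log n)$. This also gives the stated preprocessing time and space.

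A query counts the hits of right, far and tail tiles at shallow offsets directly, applies Lemma 8, and runs the three steps above in each block. Step 2 dominates, with $\hat O(\gamma^3\log n)$ stabbing queries in total. Hence $\mathrm{less}_P(S)$, and in particular $iSA[i]$, is computed in $\hat O(\log^{7.5}n)$ time.

## 5 Dynamic Suffix Array

Let $Y$ be the suffix of rank $i$ in the text $S$. We recover $Y$ in compressed form, and its length gives $SA[i]$.

Let $V$ be a string in which $\$$ occurs at most as the last letter, and let $V'$ be $V$ with its last letter incremented. The suffixes with prefix $V$ have ranks in $[\mathrm{less}_V(S),\mathrm{less}_{V'}(S))$. Two queries thus tell whether $Y$ precedes $V$, extends it, or follows all its extensions.

We first find $r$ letters of $Y$ by binary search over the alphabet. This gives a level-0 boundary of the text and its tag. Throughout, we stop as soon as $\$$ is read.

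Suppose we know $Y[0..p)$, and know that $p$ is a level-$k$ boundary of the text with a given tag. By Lemmas 2 and 3, exactly one stored word with this tag is a prefix of $Y\#[p..]$. We find it by binary search, appending each candidate to $Y[0..p)$. An end marker in a candidate is dropped if it follows $\$$, and is otherwise replaced by a fresh letter smaller than $\$$. The word found determines the next phrase and the next tag.

If the same name occurs twice in a row, with phrase $A$ and word $w$, then $w$ is a prefix of $A^\infty$. By Lemma 2, the name occurs at least $q$ times in a row exactly when the text continues with $A^{q-1}w$. Binary search on $q$ skips the repetition.

After $O(r^2)$ searches we have read enough runs to determine the level-$(k+1)$ boundary $p^*$ of Lemma 3 and its tag. We continue from there. Over all levels we make $\hat O(\log n)$ binary searches, each with $O(\log n)$ queries. The total time is $\hat O(\log^{9.5}n)$, which completes the proof of Theorem 1. □

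## 6 A Lower Bound

We use the following result of Pătraşcu and Demaine [20]. Maintain $m$ integers of $\Theta(\log m)$ bits under assignments and prefix-sum queries, using $\Theta(\log m)$-bit cells. Then the update time $t_u$ and query time $t$ satisfy
$$t_u\log(2+t/t_u)=\Omega(\log m),$$
even with amortization and Las Vegas randomization.

**Proof of Theorem 2:** Let $v_0,\dots,v_{m-1}\in[0,m)$ and put $\ell_i=im+v_i$. Over the alphabet $\$<\mathtt a<\mathtt b<\mathtt c$, take the text
$$\Big(\prod_{i=0}^{m-1}\mathtt b^{\ell_i}\,\mathtt a\,\mathtt b^{m^2-\ell_i}\,\mathtt c\Big)\,\mathtt b^{m^2}\,\$,$$
of length $n=\Theta(m^3)$. Changing one $v_i$ takes two substitutions.

For $0\le j<m$, put $d=(j+1)m$. The suffixes smaller than $\mathtt b^d\$$ are those beginning with $\mathtt b^e\$$ or $\mathtt b^e\mathtt a$ for some $e<d$. So the rank of $\mathtt b^d\$$ is
$$d+\sum_i\min(\ell_i+1,d)=(m-j)\,d+\sum_{i\le j}(im+v_i+1).$$
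One $iSA$ lookup therefore gives $v_0+\dots+v_j$.

If only $SA$ lookups are available, we find this rank by binary search. Storing the $v_i$ lets us compare any suffix with $\mathtt b^d\$$ in constant time. In both cases $t=O(t_q\log n)$, and the bound follows. □

## 7 Applications

Amir and Boneh [3, Sections 6.3–6.5] reduce several structures to suffix array lookups and longest common prefix queries. Their reductions combine directly with Theorem 1.

**Theorem 3.** *With $\log n\,(\log\log n)^{O(1)}$ expected amortized update time, one can report an entry of the Burrows-Wheeler transform or of the LCP array in $O(\log^{10}n)$ expected time. One can also find the parent or a specified child of a suffix tree node, given by its suffix array interval, in $O(\log^{11}n)$ expected time.*

**Proof:** The first two queries use $O(1)$ lookups and factor comparisons. The suffix tree queries use $O(\log n)$ of them. □

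## 8 Conclusions and Open Problems

With polylogarithmic lookups, the optimal amortized update time of a dynamic suffix array lies between $\Omega(\log n/\log\log n)$ and $\log n\,(\log\log n)^{O(1)}$.

We have not closed this gap. The natural strongest statement would be an update time matching Theorem 2 for every lookup time, and in particular constant update time with $n^\varepsilon$ lookups. Our method touches every level of the parse and cannot give this. It is also open whether near-logarithmic updates can be made deterministic and worst-case, or combined with lookups as fast as those of [13].
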